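\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Map}{Map}
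\DeclareMathOperator{\map}{map}

\begin{document}

\title{Power operations and the units of the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectrum of units of the sphere spectrum at every prime. Up to a summand $\FF_p^\times$, the spectrum $\gl\Sph_p$ is a pullback formed from $\Sph_p$ itself and the connective $K(1)$-local sphere. In particular, the additive and multiplicative cokernels of $J$ are equivalent as infinite loop spaces. The proof is a computation of power operations on spherical Witt vectors. We then determine $\gl\Sph_p[\Omega^\infty Y]$ for every connected spectrum $Y$, and use the answer to find all augmented $\EE_\infty$ maps between the spherical homologies of $\EE_\infty$ spaces such as $BU$ and $BSU$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The invertible components of an $\EE_\infty$ ring $R$ form an infinite loop space under multiplication, and so define a connective spectrum $\gl R$ \cite{May77}. Its homotopy groups can be read off from those of $R$, but its stable homotopy type depends on the power operations of $R$ and all of their coherences. For connective $X$, maps of spectra $X\to\gl R$ are the same as $\EE_\infty$ maps $\Sph[\Omega^\infty X]\to R$. For $R=\Sph$, the spectrum $\Sigma\gl\Sph$ classifies stable spherical fibrations, and maps into it give rise to $\EE_\infty$ Thom spectra.

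Li \cite{Li26} describes the cyclic power operations on $E[BU]$ and $E[BU\times\ZZ]$ by norm formulas when $E$ is even and $2$-periodic. Two motivations given there are to understand $\EE_\infty$ maps out of such rings, and to extend what is known about the homology of Eilenberg--MacLane spaces to infinite loop spaces of positive height. We take up these questions for the universal coefficient ring $\Sph$. Its power operations are also given by a norm formula, and we show that this formula is enough to identify the whole spectrum $\gl\Sph$. We then identify the units of the spherical homology of every connected $\EE_\infty$ space. The results are described in \ref{sec:intro-sphere} and \ref{sec:intro-group} below.

\subsection{The units of $\Sph$}\label{sec:intro-sphere}

Fix a prime $p$. Let $j=\tau_{\geq0}L_{K(1)}\Sph$, and let $\iota:\Sph_p\to j$ be the unit. Let $\epsilon\in\pi_0j$ be zero if $p$ is odd, and the unique element of order $2$ if $p=2$. There is a splitting $\gl\Sph_p\simeq H\FF_p^\times\oplus\uu$, where $\uu$ is $p$-complete.

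\begin{thm*}[Theorem \ref{thm:sphere}]
For every prime $p$ there is a pullback square of spectra
\[
\begin{tikzcd}
\uu \ar[r]\ar[d] & \Sph_p\ar[d,"\iota"]\\
j\ar[r,"\epsilon"] & j.
\end{tikzcd}
\]
In particular, for odd $p$,
\[\gl\Sph_p\simeq H\FF_p^\times\oplus j\oplus\fib(\Sph_p\to j).\]
\end{thm*}

This also determines the integral spectrum $\gl\Sph$ (Remark \ref{rmk:integral}). The fibers of the two vertical maps are the multiplicative and additive cokernels of $J$, so we obtain the following.

\begin{cor*}[Corollary \ref{cor:coker}]
At every prime, the multiplicative and additive cokernels of $J$ are equivalent as spectra. Moreover, there is a single map $\gl\Sph_p\to\Sph_p$ which is a $T(n)$-equivalence for all $n\geq2$.
\end{cor*}

Let us compare this with what was known. By work of Sullivan, the identity component $SG$ of $\Omega^\infty\gl\Sph$ splits at each prime as a product of spaces, the image and the cokernel of $J$. At odd primes Tornehave made this a splitting of infinite loop spaces (see \cite[Chapter VIII]{May77}), while at $p=2$ Madsen \cite{Mad75} found obstructions to a multiplicative splitting. In this work the multiplicative cokernel of $J$ is defined as a fiber, and it is not identified with a spectrum built from $\Sph$ additively. The Bousfield--Kuhn functor \cite{Kuh89} gives equivalences $L_{T(n)}\gl\Sph\simeq L_{T(n)}\Sph$ one height $n\geq1$ at a time, and Rezk \cite{Rez06} expressed their $K(n)$-localizations in terms of power operations. More recently, Carmeli \cite{Car23} computed the strict units and the strict Picard spectrum of the sphere. We are not aware of an earlier determination of the spectrum $\gl\Sph$ at any prime.

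The main idea is to look for exponential maps after a Galois extension. Every unit $u\in\pi_0R$ gives a map $\Sph\to\gl R$, but for $R=\Sph_p$ these maps miss the cokernel of $J$. Over the spherical Witt vectors of $\overline{\FF}_p$, a unit which is moved by Frobenius does better, and its exponential descends to $\Sph_p$ after restriction to $\fib(\iota)$. At $p=2$ we also need a map from $j$ to the units. We obtain it from quadratic Gauss sums over $\FF_3$, and $\epsilon$ records that Frobenius sends $\sqrt{-3}$ to $-\sqrt{-3}$.

Several ingredients are borrowed. At odd primes the map out of $j$ is Tornehave's. The operator $\Lambda_H$ of Section \ref{sec:diag} is modeled on Rezk's logarithm. The formula which our exponential induces on Burnside rings is a $p$-adic form of one introduced by Tornehave and studied by Barker \cite{Bar10}.

\subsection{The units of $\Sph[\Omega^\infty Y]$}\label{sec:intro-group}

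For the homology of an $\EE_\infty$ space the answer has the same shape, with the counit $\Sigma^\infty\Omega^\infty Y\to Y$ in place of $\Sph\to j$. Group rings are implicitly $p$-completed.

\begin{thm*}[Theorem \ref{thm:group}]
For connected spectra $Y$ there is a natural equivalence
\[\gl\Sph_p[\Omega^\infty Y]\simeq\gl\Sph_p\oplus Y^\wedge_p\oplus\fib(\Sigma^\infty\Omega^\infty Y\to Y)^\wedge_p.\]
\end{thm*}

This is a spectral analogue of the integral logarithm of Oliver and Taylor for $p$-adic group rings \cite{Oli88}, and of Coleman's logarithm for power series \cite{Col79}. There is a companion formula over $\Sph_W$, where $W=W(\overline{\FF}_p)$. Together they compute maps out of $\Sph[\Omega^\infty X]$ whenever $X$ has \emph{finite height} (Definition \ref{def:height}). This class contains Eilenberg--MacLane spectra, $ku$, $ko$, $\mathrm{tmf}$, $BP\langle n\rangle$, and their suspensions and connective covers.

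\begin{cor*}[Corollary \ref{cor:ff}]
The functor $X\mapsto\Sph_W[\Omega^\infty X]$, from connected $p$-complete spectra of finite height to augmented $\EE_\infty$ $\Sph_W$-algebras, is fully faithful.
\end{cor*}

Over $\Sph_p$ the mapping spaces acquire an extra loop space factor, as in Mandell's theorem on cochains \cite{Man01}. For instance, the homotopy classes of augmented $\EE_\infty$ self-maps of $\Sph_p[BU]$ or of $\Sph_p[BSU]$ form the completed ring of Adams operations $\ZZ_p[[\ZZ_p^\times]]$. The closest earlier result is due to Carmeli, Nikolaus, and Yuan \cite{CNY24}, who determined the $\EE_\infty$ maps between spherical group rings of finitely generated discrete abelian groups.

\section{Preliminaries}

\subsection{Power operations and units}

Let $R$ be an $\EE_\infty$ ring, $G$ a finite group, and $X$ a $G$-set with $n$ elements. Restricting the total power operation along $G\to\Sigma_n$ gives a multiplicative map
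\[\pi_0R\to R^0(BG),\qquad u\mapsto u^X.\]
It is compatible with restriction to subgroups and satisfies $u^{X\sqcup X'}=u^Xu^{X'}$. It also satisfies the binomial formula
\begin{equation}\label{eq:binomial}
(u+v)^X=\sum_{S}\mathrm{tr}_{G_S}^G\bigl(u^Sv^{X\setminus S}\bigr),
\end{equation}
where $S$ runs over representatives of the $G$-orbits of subsets of $X$, and $G_S$ is the stabilizer of $S$.

If $u$ is a unit, we also regard it as a map of spectra $u:\Sph\to\gl R$. The induced homomorphism $\Sph^0(BG)\to(\gl R)^0(BG)=R^0(BG)^\times$ sends the class of $X$ to $u^X$.

\subsection{Spherical Witt vectors and Burnside rings}

Let $W=W(\overline{\FF}_p)$, and let $\Sph_W$ be the spherical Witt vectors of $\overline{\FF}_p$ \cite[Example 5.2.7]{Lur18}. This is a $p$-complete $\EE_\infty$ ring with $\pi_*\Sph_W=W\otimes_{\ZZ_p}\pi_*\Sph_p$, and Frobenius acts on it by an $\EE_\infty$ automorphism $F$. As a spectrum it is a $p$-completed sum of copies of $\Sph$, and $\Sph_p\to\Sph_W$ is the inclusion of a summand.

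Let $\uu$ and $\uu_W$ be obtained from $\gl\Sph_p$ and $\gl\Sph_W$ by keeping the components congruent to $1$ mod $p$. Both are $p$-complete. The endomorphism $F-1$ of $W$ is surjective with kernel $\ZZ_p$, and the endomorphism $u\mapsto F(u)/u$ of $1+pW$ is surjective with kernel $1+p\ZZ_p$. Hence there is a fiber sequence
\begin{equation}\label{eq:descent}
\uu\longrightarrow\uu_W\xrightarrow{F-1}\uu_W,
\end{equation}
which is short exact on homotopy groups.

Now let $G$ be a finite $p$-group. Write $\cC$ for the set of conjugacy classes of its subgroups, and $\cC_\cyc$ for the subset of cyclic ones. Let $A(G)$ be the Burnside ring tensored with $\ZZ_p$. The \emph{marks} $\phi_H(X)=|X^H|$ define an injective ring homomorphism $\phi:A(G)\to\ZZ_p^{\cC}$ with finite cokernel. They are all congruent mod $p$, and $A(G)$ is a local ring whose maximal ideal $\mm$ has index $p$.

\begin{fact}[The Segal conjecture, \cite{Car84}]
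The map $A(G)\to\Sph_p^0(BG)$ is an isomorphism, and every $\Sph_p^i(BG)$ is a finitely generated $\ZZ_p$-module.
\end{fact}

\begin{lemma}\label{lem:segal}
The map $W\otimes_{\ZZ_p}A(G)\to\Sph_W^0(BG)$ is an isomorphism.
\end{lemma}

\begin{proof}
Choose a model of $BG$ with finite skeleta $Z_m$. For each $i$, the groups $(\Sph/p)^i(Z_m)$ form a tower of finite groups with finite limit. Such a tower is pro-constant, so its limit commutes with $\overline{\FF}_p\otimes-$ and with $W\otimes-$, and no $\lim^1$ appears. Thus $\Sph_W\otimes_{\Sph_p}\Sph_p^{BG}\to\Sph_W^{BG}$ is an equivalence mod $p$. The target is $p$-complete, and so is the source, since its homotopy groups are finitely generated over $W$.
\end{proof}

We extend the marks $W$-linearly. By the lemma, $\uu^0(BG)=1+\mm$ is a subgroup of $\uu_W^0(BG)$, and the marks of an element of $\uu_W^0(BG)$ lie in $1+pW$.

\subsection{The image of $J$}

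Let $L=L_{K(1)}\Sph$. For odd $p$, fix a prime $\ell$ which topologically generates $\ZZ_p^\times$. Then $L$ is the fiber of $\psi^\ell-1$ on $KU_p$. For $p=2$ it is the fiber of $\psi^3-1$ on $KO_2$.

Since $L_{K(1)}j=L$, a map from $j$ to a $K(1)$-local spectrum is determined up to homotopy by the image of $1\in\pi_0j$. The same holds for self-maps of $j$, because $[j,j]=[j,L]$.

\begin{fact}[{\cite{Ada66}, \cite[Section 8]{Rav84}}]\label{fact:j}
The groups $\pi_nj$ are finite for $n\geq1$, and $\iota$ is surjective on $\pi_n$ for $n\geq2$. For odd $p$ we have $\pi_0j=\ZZ_p$ and $\pi_1j=0$. For $p=2$ we have $\pi_0j=\ZZ_2\oplus\FF_2\{\epsilon\}$ and $\pi_1j=\FF_2\{\eta,\eta\epsilon\}$.
\end{fact}

The next fact follows from the Atiyah--Segal completion theorem \cite{AS69} by taking invariants of Adams operations.

\begin{fact}\label{fact:char}
For a finite $p$-group $G$, the $\ZZ_p$-module $j^0(BG)=L^0(BG)$ is finitely generated. Evaluating characters at generators of cyclic subgroups gives a rational isomorphism
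\[\chi=(\chi_H):j^0(BG)\to\QQ_p^{\cC_\cyc},\]
and $\chi_H(\iota X)=\phi_H(X)$ for $X\in A(G)$.
\end{fact}

We also need algebraic models for $j$. Let $GW(\FF_3)$ be the connective spectrum obtained by group completing the groupoid of nondegenerate quadratic spaces over $\FF_3$.

\begin{fact}[\cite{Qui72}, \cite{Fri76}; as spectra, \cite{May77}, \cite{FP78}]\label{fact:models}
Brauer lifting gives maps of spectra $K(\FF_\ell)\to L$ for odd $p$, and $GW(\FF_3)\to L$ for $p=2$. These preserve rank, and they are $p$-adic isomorphisms on $\pi_n$ for $n\geq1$.
\end{fact}

They are also $p$-adic isomorphisms on $\pi_0$. This is clear for odd $p$. For $p=2$, the group $\pi_0GW(\FF_3)=\ZZ\oplus\ZZ/2$ has torsion class $\langle-1\rangle-\langle1\rangle$. Its product with $\eta$ is nonzero, because the coordinate swaps on $\langle1,1\rangle$ and $\langle-1,-1\rangle$ have different spinor norms. So this class has nonzero image in $\pi_0L$, and the image must be $\epsilon$.

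After rescaling by a unit of $\pi_0j$, we therefore have identifications
\[j\simeq K(\FF_\ell)^\wedge_p\quad(p\text{ odd}),\qquad j\simeq GW(\FF_3)^\wedge_2\quad(p=2),\]
under which $1$ corresponds to $[\FF_\ell]$ and to $\langle1\rangle$. For $p=2$, the automorphism $(V,q)\mapsto(V,-q)$ sends $1$ to $1+\epsilon$, so it is multiplication by $1+\epsilon$.

\subsection{Spectra of finite height}

This subsection is used only for applications. We write $\map$ for mapping spectra.

\begin{defn}\label{def:height}
A spectrum $X$ has \emph{finite height} if, for some $n$, the fiber of $X/p\to L_n^fX/p$ is bounded above.
\end{defn}

Examples are $j$, Eilenberg--MacLane spectra, and the fp spectra of Mahowald and Rezk \cite{MR99}, which include $ku$, $ko$, $\mathrm{tmf}$, and $BP\langle n\rangle$ after $p$-completion.

\begin{lemma}\label{lem:null}
If $X$ has finite height and $Z$ is a pointed space, then $\map(X,(\Sigma^\infty Z)^\wedge_p)=0$.
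\end{lemma}

\begin{proof}
Let $N=(\Sigma^\infty Z)^\wedge_p$. As $N$ is $p$-complete, it suffices to treat $X/p$. The spectrum $N$ is bounded below, hence $H\FF_p$-local, while $L_n^fX/p$ is $H\FF_p$-acyclic. The fiber of $X/p\to L_n^fX/p$ is bounded above and $p$-power torsion, so it is built from shifts of $H\FF_p$ by colimits. Finally, $\map(H\FF_p,N)=0$ because suspension spectra are harmonic \cite{HR92}.
\end{proof}

\section{Operations on the sphere}\label{sec:sphere}

Define
\[P=\fib\bigl(\partial:j\oplus\Sph_p\to j\bigr),\qquad\partial=(\epsilon,\iota).\]
Since $\epsilon=-\epsilon$, this is the pullback displayed in the introduction.

\begin{theorem}\label{thm:sphere}
There is an equivalence of spectra $\Theta:P\to\uu$.
\end{theorem}

\begin{rmk}\label{rmk:integral}
The homotopy groups of $\gl\Sph$ are finite, so it is the product of its $p$-completions. The map $(\gl\Sph)^\wedge_p\to\uu$ is an isomorphism on $\pi_n$ for $n\geq1$, and on $\pi_0$ it is the inclusion of the torsion subgroup. Thus $(\gl\Sph)^\wedge_p$ is obtained from $P$ by keeping the torsion components.
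\end{rmk}

We first compute the power operations on $\Sph_W$ and diagonalize them. We then construct $\Theta$ and show that it is surjective on the cohomology of finite $p$-groups. The Barratt--Priddy--Quillen theorem will finish the proof. Throughout, $G$ is a finite $p$-group.

\subsection{The norm formula}

\begin{prop}\label{prop:norm}
Let $u\in W$, let $X$ be a finite $G$-set, and let $H\leq G$. Then
\[\phi_H(u^X)=\prod_{O\in H\backslash X}F^{s(O)}(u),\qquad\text{where }|O|=p^{s(O)}.\]
\end{prop}

\begin{proof}
By restricting to $H$ and decomposing $X$ into orbits, we may assume that $H=G$ and that $X$ is transitive, with $p^s$ elements. Then $\emptyset$ and $X$ are the only $G$-invariant subsets of $X$. The mark $\phi_G$ kills transfers from proper subgroups, so \eqref{eq:binomial} shows that $u\mapsto\phi_G(u^X)$ is additive. It is therefore a ring endomorphism of $W$. Modulo $p$ it agrees with $\phi_1(u^X)=u^{p^s}$. An endomorphism of $W$ is determined by its reduction mod $p$, so this one is $F^s$.
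\end{proof}

\subsection{Diagonalizing the operations}\label{sec:diag}

Let $\mu$ be the M\"obius function of the lattice of subgroups of $G$, and let $d(H)$ be the minimal number of generators of $H$. For $m=p^s$, write $T_m$ for the operator $(F/p)^s$ on $W[1/p]$. Define homomorphisms
\begin{align*}
\Lambda_H&:\uu_W^0(BG)\to W[1/p], & \Lambda_H(y)&=\sum_{N\leq H}\mu(N,H)\,T_{[H:N]}\log\phi_N(y),\\
\lambda_d&:1+pW\to W[1/p], & \lambda_d(u)&=\prod_{i=0}^{d-1}(1-p^{i-1}F)\,\log u.
\end{align*}
A unit $u\in1+pW$ gives a map $\Sph_p\to\uu_W$, so $u^X$ is defined for all $X\in A(G)$.

\begin{prop}\label{prop:diag}
For $u\in1+pW$ and $X\in A(G)$, we have
\[\Lambda_H(u^X)=\phi_H(X)\,\lambda_{d(H)}(u).\]
\end{prop}

\begin{proof}
Both sides are $\ZZ_p$-linear in $X$, so we may take $X$ to be a $G$-set. Write $H_x$ for the stabilizer of $x$ in $H$. For $N\leq H$, Proposition \ref{prop:norm} gives
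\[\log\phi_N(u^X)=\sum_{x\in X}T_{[N:N\cap H_x]}\log u.\]
Therefore
\[\Lambda_H(u^X)=\sum_{x\in X}\sum_{N\leq H}\mu(N,H)\,T_{[H:N\cap H_x]}\log u.\]

Suppose that $H_x\neq H$. For every $B\leq H_x$, the sum of $\mu(N,H)$ over all $N$ with $N\cap H_x\geq B$ is zero, since these are exactly the $N$ between $B$ and $H$. By downward induction on $B$, the sum over all $N$ with $N\cap H_x=B$ is zero as well. Hence $x$ contributes nothing.

Each point fixed by $H$ contributes $\sum_N\mu(N,H)T_{[H:N]}\log u$. By Hall's formula \cite{Hal36}, $\mu(N,H)$ is $(-1)^sp^{\binom s2}$ if $N$ contains the Frattini subgroup and has index $p^s$, and is zero otherwise. With $d=d(H)$, the $q$-binomial theorem gives
\[\sum_{N\leq H}\mu(N,H)T_{[H:N]}=\sum_{s=0}^d(-1)^sp^{\binom s2}\binom ds_{\!p}(F/p)^s=\prod_{i=0}^{d-1}(1-p^{i-1}F).\qedhere\]
\end{proof}

The factor $1-F$ occurs in $\lambda_{d(H)}$ exactly when $H$ is not cyclic. This is why units of $\ZZ_p$ do not suffice.

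\subsection{Gauss sums}

\begin{prop}\label{prop:gamma}
There is a map $\gamma:j\to\uu_W$ with the following properties, where $g=\gamma(1)\in1+pW$.
\begin{enumerate}
\item $\log g\in p\ZZ_p^\times$.
\item $(F-1)\circ\gamma\simeq\gamma\circ\epsilon$.
\item For every space $Z$, the map $\gamma:j^0(Z)\to\uu_W^0(Z)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Let $p$ be odd. Sending an $\FF_\ell$-vector space to its underlying set carries direct sums to products. This gives Tornehave's map $K(\FF_\ell)\to\gl\Sph_p$. Let $\gamma$ be the $p$-completion of its composite with $\gl\Sph_p\to\uu\to\uu_W$. Then $g$ is $\ell$ times a root of unity, so (1) holds by the choice of $\ell$. Property (2) holds because $\gamma$ factors through $\uu$ and $\epsilon=0$.

Let $p=2$, and let $C_3$ be the additive group of $\FF_3$. A quadratic space determines a finite set $q:V\to C_3$ over $C_3$. This construction is symmetric monoidal from orthogonal sum to the convolution product. Finite sets over $C_3$, under disjoint union and convolution, have group completion $\Sph[C_3]$. So we get an $\EE_\infty$ map from quadratic spaces to the multiplicative monoid $\Omega^\infty\Sph[C_3]$.

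Choose a primitive cube root of unity $\omega\in W$. Since $\Sph_2[C_3]$ is \'etale over $\Sph_2$, its $\EE_\infty$ $\Sph_2$-algebra maps to $\Sph_W$ correspond to ring maps on $\pi_0$ \cite[Section 7.5]{LurHA}. Thus $a\mapsto\omega^a$ defines a map $\Sph_2[C_3]\to\Sph_W$, and this map intertwines inversion on $C_3$ with $F$. The composite sends $(V,q)$ to its Gauss sum
\[\sum_{v\in V}\omega^{q(v)}=\pm(1+2\omega)^{\dim V}\in1+2W.\]
Group completion and $2$-completion now give $\gamma:j\to\uu_W$. Here $g=1+2\omega$ and $g^2=-3$, so $\log g=\frac12\log(-3)\in2\ZZ_2^\times$. By construction $\gamma$ intertwines $q\mapsto-q$ with $F$. That is, $F\gamma\simeq\gamma(1+\epsilon)$, which is (2).

For (3), at any prime, we use Rezk's natural logarithm $\gl R\to R$ for $K(1)$-local $\EE_\infty$ rings $R$. On $\pi_0$ of a torsion-free ring it is $x\mapsto\frac1p\log(x^p/\psi(x))$, where $\psi$ is the canonical Frobenius lift \cite[Theorem 1.9]{Rez06}. Consider the composite
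\[j\xrightarrow{\gamma}\uu_W\to\gl L_{K(1)}\Sph_W\to L_{K(1)}\Sph_W,\]
and let $e\in W\otimes\pi_0L$ be the image of $1$. By naturality, the image of $e$ in $\pi_0(KU\otimes\Sph_W)^\wedge_p=W$ is $(1-F/p)\log g$, which is a unit by (1). The ring $W\otimes\pi_0L$ is local, so $e$ is a unit. The composite is therefore the canonical map $j\to L\to L_{K(1)}\Sph_W$ followed by an equivalence. Since $j^0(Z)=L^0(Z)$ and $L$ is a summand of $L_{K(1)}\Sph_W$, this proves (3).
\end{proof}

\subsection{The comparison map}

Choose $w\in1+pW$ with
\[F(w)/w=g.\]
As maps $\Sph_p\to\uu_W$, this says $(F-1)\circ w\simeq\gamma\circ\iota$. Together with Proposition \ref{prop:gamma}(2), it makes the right-hand square below commute. We choose a homotopy and define $\Theta$ to be the induced map on fibers, using \eqref{eq:descent}:
\[
\begin{tikzcd}
P\ar[r]\ar[d,dashed,"\Theta"] & j\oplus\Sph_p\ar[r,"\partial"]\ar[d,"{(\gamma,w)}"] & j\ar[d,"\gamma"]\\
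\uu\ar[r] & \uu_W\ar[r,"F-1"] & \uu_W.
\end{tikzcd}
\]
Since $(F-1)\log w=\log g\in p\ZZ_p^\times$, we have
\begin{equation}\label{eq:eigen}
\lambda_0(g)\in p\ZZ_p^\times,\qquad\lambda_1(g)\in\ZZ_p^\times,\qquad\lambda_d(g)=0\ \text{ and }\ \lambda_d(w)\in\ZZ_p^\times\quad\text{for }d\geq2.
\end{equation}

\begin{prop}\label{prop:onto}
For every finite $p$-group $G$, the map $\Theta:P^0(BG)\to\uu^0(BG)$ is surjective.
\end{prop}

We prove this by comparing volumes. Let $N$ be a finitely generated $\ZZ_p$-module, $S$ a finite set, and $\alpha:N\to\QQ_p^S$ a linear map which is a rational isomorphism. Put
\[\vol(N,\alpha)=|\ker\alpha|\cdot\mathrm{meas}(\alpha N),\]
where Haar measure is normalized to give $\ZZ_p^S$ measure $1$. Passing to a submodule of finite index divides the volume by that index. Composing $\alpha$ with an invertible matrix $D$ multiplies the volume by $|\det D|_p$. Finally, volume is multiplicative in short exact sequences lying over a coordinate sequence $\QQ_p^{S'}\to\QQ_p^{S'\sqcup S''}\to\QQ_p^{S''}$.

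\begin{proof}[Proof of Proposition \ref{prop:onto}]
Write $A=A(G)$, $J=j^0(BG)$, and $U=\uu^0(BG)=1+\mm$. Let $M$ be the kernel of $\partial:J\oplus A\to J$. Then $P^0(BG)$ surjects onto $M$. Since $U$ injects into $\uu_W^0(BG)$, the map $\Theta$ factors through
\[f:M\to U,\qquad f(\rho,X)=\gamma(\rho)\,w^X.\]
We will show that $f$ is bijective. Put $V=\vol(A,\phi)$.

\emph{The volume of $U$.} The logarithm identifies $1+p^2A$ with $p^2A$, and $[U:1+p^2A]=[\mm:p^2A]$. Hence $\vol(U,\log\phi)=\vol(\mm,\phi)=V/p$. On $U$ the marks are fixed by $F$. So $\Lambda=(\Lambda_H):U\to\QQ_p^\cC$ is obtained from $\log\phi$ by a matrix over $\QQ_p$, and this matrix is unitriangular when subgroups are ordered by size. Therefore
\begin{equation}\label{eq:volU}
\vol(U,\Lambda)=V/p.
\end{equation}

\emph{The volume of $M$.} Give $J\oplus A$ the coordinates $(\chi(\rho),\phi(X))$. Since $\epsilon$ is torsion, Fact \ref{fact:char} gives $\chi_H(\partial(\rho,X))=\phi_H(X)$ for cyclic $H$. Thus $\partial$ lies over a coordinate projection, and its image $J'\subseteq J$ has finite index. On $M$, the marks of $X$ at cyclic subgroups vanish. The remaining coordinates form a rational isomorphism $\beta:M\to\QQ_p^\cC$, given by
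\[\beta_H(\rho,X)=\begin{cases}\chi_H(\rho)&\text{if $H$ is cyclic,}\\ \phi_H(X)&\text{otherwise.}\end{cases}\]
Multiplicativity gives $\vol(M,\beta)\vol(J',\chi)=\vol(J,\chi)\,V$. Hence
\begin{equation}\label{eq:volM}
\vol(M,\beta)\geq V.
\end{equation}

\emph{The matrix of $f$.} For $\rho\in J$ we can write $p^m\rho=\iota X'$ with $X'\in A$, and then $\gamma(\rho)^{p^m}=g^{X'}$. By Proposition \ref{prop:diag} and \eqref{eq:eigen}, it follows that $\Lambda_H(\gamma(\rho))$ is $\chi_H(\rho)\lambda_{d(H)}(g)$ for cyclic $H$, and is zero for noncyclic $H$. For $(\rho,X)\in M$, we also have $\Lambda_H(w^X)=\phi_H(X)\lambda_{d(H)}(w)$, and this is zero for cyclic $H$. Consequently
\[\Lambda\circ f=D\circ\beta,\]
where $D$ is diagonal, with entry $\lambda_{d(H)}(g)$ at cyclic $H$ and $\lambda_{d(H)}(w)$ at noncyclic $H$. By \eqref{eq:eigen}, the entry at the trivial subgroup has valuation one and all other entries are units. So $|\det D|_p=1/p$.

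\emph{Conclusion.} The kernel of $f$ lies in the kernel of $\beta$, so it is torsion. As $A$ is torsion-free, a torsion element of $M$ has the form $(\rho,0)$, and $f(\rho,0)=\gamma(\rho)$. Proposition \ref{prop:gamma}(3) now shows that $f$ is injective. Hence, by \eqref{eq:volU} and \eqref{eq:volM},
\[\vol(f(M),\Lambda)=\vol(M,D\beta)\geq V/p=\vol(U,\Lambda).\]
Since $f(M)\subseteq U$, we conclude that $f(M)=U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
By Fact \ref{fact:j}, the map $\partial$ is surjective on all homotopy groups. This gives short exact sequences
\[0\to\pi_nP\to\pi_nj\oplus\pi_n\Sph_p\to\pi_nj\to0.\]
Thus $P$ is connective, and $\pi_0\Theta$ is the bijection $f$ above for the trivial group. For $n\geq1$, the groups $\pi_nP$ and $\pi_n\uu\cong\pi_n\Sph_p$ are finite of the same order. It remains to show that $\pi_n\Theta$ is surjective for $n\geq1$.

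By the transfer, $\Sigma^\infty_+B\Sigma_m$ is a $p$-local retract of $\Sigma^\infty_+BG$, where $G$ is a Sylow $p$-subgroup. So Proposition \ref{prop:onto} shows that $P^0(B\Sigma_m)\to\uu^0(B\Sigma_m)$ is surjective for every $m$.

The space $SG$ is the degree one component of $\Omega^\infty\Sph$. The Barratt--Priddy--Quillen theorem \cite{BP72} provides a homology equivalence $B\Sigma_\infty\to SG$. Let $y\in\uu^0(SG)=\uu^0(B\Sigma_\infty)$ be the class of the canonical map $SG\to\Omega^\infty\uu$.

Write $B\Sigma_\infty$ as an increasing union of connected finite complexes $Z_i$. Each $Z_i$ lies in some $B\Sigma_m$, so $y|_{Z_i}$ lifts to $P^0(Z_i)$. The set of such lifts is finite, because $\pi_0\Theta$ is injective and the higher homotopy groups of $P$ are finite. We can therefore choose the lifts compatibly. The groups $\uu^{-1}(Z_i)$ are finite, so $\uu^0(B\Sigma_\infty)=\lim_i\uu^0(Z_i)$. The Milnor sequence for $P$ then gives a lift of $y$ to $P^0(B\Sigma_\infty)=P^0(SG)$.

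Thus $SG\to\Omega^\infty\uu$ factors through $\Omega^\infty\Theta$ up to homotopy. For $n\geq1$ it induces the surjection $\pi_n\Sph\to\pi_n\Sph_p$, so $\pi_n\Theta$ is surjective.
\end{proof}

Define the additive and multiplicative cokernels of $J$ by
\[c_\oplus=\fib(\Sph_p\to\tau_{\geq0}L_{K(1)}\Sph),\qquad c_\otimes=\fib(\uu\to\tau_{\geq0}L_{K(1)}\uu).\]
At $p=2$ it is customary to pass further to connected covers.

\begin{cor}\label{cor:coker}
There is an equivalence $c_\otimes\simeq c_\oplus$. There is also a map $\gl\Sph_p\to\Sph_p$ which is a $T(n)$-equivalence for every $n\geq2$.
\end{cor}

\begin{proof}
The projection $P\to j$ has fiber $c_\oplus$, which is $K(1)$-acyclic. Hence this projection is the map $P\to\tau_{\geq0}L_{K(1)}P$, and its fiber is also $c_\otimes$. The other projection $P\to\Sph_p$ has fiber $\fib(\epsilon:j\to j)$, which is $T(n)$-acyclic for $n\geq2$.
\end{proof}

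\section{Example calculations}

We illustrate the construction, and compare the theorem with some known facts.

\subsection{The first unit in the cokernel of $J$}

Let $p$ be odd and $G=C_p\times C_p$. The kernel of $\iota:A(G)\to j^0(BG)$ is generated by
\[X=[G/1]-\sum_{|C|=p}[G/C]+p[G/G].\]
Its mark at $G$ is $p$, and its other marks are zero. Proposition \ref{prop:norm} shows that $u^X=1$ for every $u\in1+p\ZZ_p$. On the other hand, $F^s(w)=g^sw$. So $w^X$ has mark $1$ at every proper subgroup, while
\[\phi_G(w^X)=F^2(w)\,F(w)^{-(p+1)}\,w^p=g^{1-p}.\]
Thus $w^X$ is fixed by Frobenius, and it topologically generates the group $1+\ZZ_pX$.

\subsection{The prime $2$}

The group $\pi_1P$ is generated by $(\eta\epsilon,0)$, and $\eta^2\epsilon=0$ in $\pi_*j$. So $\eta$ acts trivially on $\pi_1\gl\Sph$, although it acts nontrivially on $\pi_1\Sph$. This agrees with the fact that $\pi_1\gl\Sph$ comes from $\pi_1SO$, where $\pi_2SO=0$.

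A section of $P\to j$ would give a map $s:j\to\Sph_2$ with $\iota s\simeq\epsilon$. Lemma \ref{lem:null} forces $s=0$, but $\epsilon\neq0$. So the image of $J$ does not split off in this way at $p=2$, as one expects from \cite{Mad75}. The theorem identifies the obstruction: it is the composite of $\epsilon:j\to j$ with the boundary map $j\to\Sigma c_\oplus$.

\subsection{Strict units}

For $X$ of finite height, Theorem \ref{thm:sphere} and Lemma \ref{lem:null} give
\[\map(X,\uu)\simeq\fib\bigl(\epsilon:\map(X,j)\to\map(X,j)\bigr).\]
Take $X=H\ZZ$. Since $\map(H\ZZ,L)=0$, we have $\map(H\ZZ,j)\simeq\map(H\ZZ,\Sigma^{-1}\tau_{<0}L)$, whose homotopy lies in degrees at most $-2$. Hence $\pi_i\map(H\ZZ,\uu)=0$ for $i\geq-1$. In particular the strict units of $\Sph_p$ are $\FF_p^\times$, in agreement with \cite{Car23}.

\section{Results for $\Sph[\Omega^\infty Y]$, $\Sph[BU]$, and $\Sph[BSU]$}

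For $R=\Sph_p$ or $\Sph_W$, write $R[\Omega^\infty Y]=(R\otimes\Sigma^\infty_+\Omega^\infty Y)^\wedge_p$. This is an augmented $\EE_\infty$ $R$-algebra, so
\[\gl R[\Omega^\infty Y]\simeq\gl R\oplus U_R(Y),\]
where $U_R(Y)$ is the fiber of the augmentation on units. There is a tautological map $\kappa:Y\to U_R(Y)$. Put
\[I(Y)=\Sigma^\infty\Omega^\infty Y,\qquad I_2(Y)=\fib(I(Y)\to Y).\]

\subsection{The spectrum of units}

\begin{theorem}\label{thm:group}
For spectra $Y$ with $\pi_nY=0$ for $n\leq0$, there are natural equivalences
\begin{enumerate}
\item $Y^\wedge_p\oplus I_2(Y)^\wedge_p\simeq U_{\Sph_p}(Y)$,
\item $Y^\wedge_p\oplus(\Sph_W\otimes I(Y))^\wedge_p\simeq U_{\Sph_W}(Y)$.
\end{enumerate}
In both cases the first summand is included by $\kappa$.
\end{theorem}

As in Section \ref{sec:sphere}, we construct an exponential over $\Sph_W$ and descend it. This time we test it on Goodwillie derivatives.

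\begin{fact}[{\cite{Goo03}, \cite[Section 2.1]{Kuh06}}]\label{fact:tower}
On connective spectra, the Taylor tower $\{B_n(Y)\}$ of $\Sigma^\infty_+\Omega^\infty Y$ is a tower of augmented $\EE_\infty$ rings with layers $D_nY=(Y^{\otimes n})_{h\Sigma_n}$. For connected $Y$, the connectivity of $\Sigma^\infty_+\Omega^\infty Y\to B_n(Y)$ tends to infinity with $n$.

For $Y=\Sph$, write $\pi_0\Sigma^\infty_+\Omega^\infty\Sph=\ZZ[t^{\pm1}]$ and $x=t-1$. The tower then agrees with the tower of truncations of the free $\EE_\infty$ ring on $x$. In particular it is split as a tower of spectra, $\pi_0B_n(\Sph)=\ZZ[x]/x^{n+1}$, and $x^n$ generates $\pi_0D_n\Sph$.
\end{fact}

The exponentials are given by the following power series. Here $F$ acts on $W[[x]]$ through the coefficients.

\begin{lemma}\label{lem:dwork}
For $c\in W$, put $c_1=c$ and $c_n=(1-p^{n-1}F)^{-1}(1-F)c$ for $n\geq2$. Then
\[w_c=\exp\Bigl(\sum_{n\geq1}c_n\frac{(\log t)^n}{n!}\Bigr)\]
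lies in $1+xW[[x]]$. If $F(c)-c=1$, then $F(w_c)/w_c=t$.
\end{lemma}

\begin{proof}
The first claim is Dwork's argument. Let $\psi$ be the Frobenius lift on $W[[x]]$ which is $F$ on coefficients and sends $t$ to $t^p$. Then $(1-\psi/p)\log w_c=(c-F(c))\,x$. Hence
\[w_c^p/\psi(w_c)=\exp\bigl(p(c-F(c))x\bigr)\in1+pxW[[x]].\]
The coefficient of $x$ in $w_c$ is $c\in W$. Suppose that $n\geq2$ and that $w_c=v\cdot(1+bx^n+\cdots)$, with $v\in1+xW[[x]]$ and $b\in W[1/p]$. Since $v^p/\psi(v)\in1+pxW[[x]]$, comparing coefficients of $x^n$ gives $pb-p^nF(b)\in pW$. So $b\in W$, and integrality follows by induction.

The map $c\mapsto w_c$ is an $F$-equivariant homomorphism with $w_1=t$. This gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
\emph{The tower of units.} For connective $Y$, let
\[U_{R,n}(Y)=\fib\bigl(\gl(R\otimes B_n(Y))^\wedge_p\to\gl R\bigr),\qquad\widehat U_R=\lim_nU_{R,n},\]
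where the ring is completed before taking units. By Fact \ref{fact:tower}, $\widehat U_R(Y)=U_R(Y)$ for connected $Y$.

Goodwillie's delooping theorem, applied in augmented $\EE_\infty$ rings \cite[Section 6.1.2]{LurHA}, exhibits $B_n(Y)\to B_{n-1}(Y)$ naturally as a square-zero extension by $D_nY$. On units, a square-zero extension by a connective module has that module as its fiber. So there are natural fiber sequences
\[(R\otimes D_nY)^\wedge_p\to U_{R,n}(Y)\to U_{R,n-1}(Y).\]
In particular $U_{R,n}$ is $n$-excisive. Checking on these layers, we also obtain a fiber sequence
\begin{equation}\label{eq:descent2}
\widehat U_{\Sph_p}\longrightarrow\widehat U_{\Sph_W}\xrightarrow{F-1}\widehat U_{\Sph_W}.
\end{equation}

\emph{Exponential maps.} We have $I(Y)=\Sigma^\infty\Map(\Sph,Y)$. By the Yoneda lemma, homotopy classes of natural transformations $I\to\widehat U_{\Sph_W}$ therefore correspond to elements of
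\[\pi_0\widehat U_{\Sph_W}(\Sph)=1+xW[[x]].\]
The composite of the counit $I(Y)\to Y$ with $\kappa$ corresponds to $t$. Let $e_c$ be the transformation corresponding to $w_c$.

Let us compute $e_c$ on $\pi_0$ at $Y=\Sph$. By naturality for the degree $m$ map of $\Sph$, it sends $t^m-1$ to $w_c(t^m)$. Therefore, for $n\geq1$,
\[\log e_c(x^n)=\sum_{r\geq1}c_r\frac{(\log t)^r}{r!}\sum_{m=0}^n(-1)^{n-m}\binom nm m^r.\]
The inner sum is $0$ for $r<n$ and $n!$ for $r=n$. Hence
\begin{equation}\label{eq:degree}
e_c(x^n)\equiv1+c_nx^n\pmod{x^{n+1}}.
\end{equation}

\emph{The two maps.} For (1), choose $c$ with $F(c)-c=1$. By Lemma \ref{lem:dwork}, there is a commutative square of functors
\[
\begin{tikzcd}
I(Y)\ar[r]\ar[d,"e_c"'] & Y\ar[d,"\kappa"]\\
\widehat U_{\Sph_W}(Y)\ar[r,"F-1"] & \widehat U_{\Sph_W}(Y).
\end{tikzcd}
\]
By \eqref{eq:descent2}, it induces a map $I_2\to\widehat U_{\Sph_p}$ on fibers. Adding $\kappa$ gives
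\[Y\oplus I_2(Y)\to\widehat U_{\Sph_p}(Y).\]

For (2), write $W=\ZZ_p\oplus W'$ as a $\ZZ_p$-module, so that $1-F:W'\to W$ is an isomorphism. The module $W'$ is the completion of a free $\ZZ_p$-module on a subset $S\subset W'$, and $(\bigoplus_S\Sph)^\wedge_p\simeq\Sph_W$ as spectra. The maps $\kappa$ and $e_c$ for $c\in S$ give
\[Y\oplus\bigoplus_SI(Y)\to\widehat U_{\Sph_W}(Y).\]

\emph{Comparison of layers.} Since $U_{R,n}$ is $n$-excisive, each of these two maps induces a map from the Taylor tower of its source to $\{U_{R,n}\}$. For connected $Y$ all the towers converge. So it suffices to show that the maps on layers are mod $p$ equivalences.

The $n$-th layer of the source is $C_n\otimes D_nY$, where $C_n$ is a sum of copies of $\Sph$. A map of homogeneous functors $C_n\otimes D_nY\to(R\otimes D_nY)^\wedge_p$ is a mod $p$ equivalence if the induced map of coefficient spectra $C_n\to R$ is one. This holds if $(\pi_0C_n)^\wedge_p\to\pi_0R$ is an isomorphism. We can read off that map on $\pi_0$ at $Y=\Sph$, because $\Sph^{\otimes n}\to D_n\Sph$ is an isomorphism on $\pi_0$. Thus it is given by \eqref{eq:degree}, together with $\kappa(1)=1+x$.

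In case (1), the map is the identity of $\ZZ_p$ for $n=1$. For $n\geq2$ it is multiplication by the unit $c_n=-(1-p^{n-1})^{-1}$. In case (2), it is $\ZZ_p\oplus W'\to W$ for $n=1$. For $n\geq2$ it is
\[(1-p^{n-1}F)^{-1}(1-F):W'\to W.\]
All of these are isomorphisms.
\end{proof}

\subsection{Maps between homologies}

\begin{cor}\label{cor:ff}
Let $X$ be a connective spectrum of finite height, and let $Y$ be a connected spectrum. Then the natural map
\[\Map(X,Y^\wedge_p)\to\Map^{\mathrm{aug}}_{\Sph_W}\bigl(\Sph_W[\Omega^\infty X],\Sph_W[\Omega^\infty Y]\bigr)\]
to the space of augmented $\EE_\infty$ $\Sph_W$-algebra maps is an equivalence. Over $\Sph_p$ we have
\[\Map^{\mathrm{aug}}_{\Sph_p}\bigl(\Sph_p[\Omega^\infty X],\Sph_p[\Omega^\infty Y]\bigr)\simeq\Map(X,Y^\wedge_p)\times\Omega\Map(X,Y^\wedge_p),\]
and the natural map is the inclusion of the first factor.
\end{cor}

\begin{proof}
By adjunction, the space of augmented $R$-algebra maps is $\Map(X,U_R(Y))$. Both $I(Y)^\wedge_p$ and $(\Sph_W\otimes I(Y))^\wedge_p$ are completed suspension spectra, so they receive no maps from $X$ by Lemma \ref{lem:null}. It follows that $\map(X,I_2(Y)^\wedge_p)\simeq\Sigma^{-1}\map(X,Y^\wedge_p)$. Now apply Theorem \ref{thm:group}.
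\end{proof}

\begin{cor}
Let $Z$ be $BU$ or $BSU$. Every augmented $\EE_\infty$ self-map of $\Sph_p[Z]$ is homotopic to one induced by an infinite loop self-map of $Z^\wedge_p$, and the latter is unique up to homotopy. The set of homotopy classes is $\ZZ_p[[\ZZ_p^\times]]$, where $k\in\ZZ_p^\times$ corresponds to the Adams operation $\psi^k$.
\end{cor}

\begin{proof}
Take $X=Y=\tau_{\geq m}KU$ with $m=2$ or $4$. Since $X$ is $m$-connective and $L_{K(1)}X=KU_p$, we have
\[\Map(X,Y^\wedge_p)\simeq\Map(X,KU_p)\simeq\Map(KU_p,KU_p).\]
This space has $\pi_0=\ZZ_p[[\ZZ_p^\times]]$ and $\pi_1=0$. The claim follows from Corollary \ref{cor:ff}.
\end{proof}

\end{document}
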